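\documentclass[oneside]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newcommand{\bbN}{{\mathbb{N}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbT}{{\mathbb{T}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\calN}{{\mathcal{N}}}
\newcommand{\sfn}{{\mathsf{n}}}
\newcommand{\bfe}{{\mathbf{e}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks
\numberwithin{equation}{section}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Open Gaps for the Skew-Shift Operator]{Open Gaps in the Spectrum of the \\ Skew-Shift Schr\"odinger Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the discrete Schr\"odinger operator whose potential is obtained by sampling $2\lambda\cos(2\pi\omega_2)$ along the orbits of the skew shift with frequency $\alpha$. Its spectrum has long been conjectured to be an interval for every coupling $\lambda$. We disprove this conjecture for Lebesgue almost every $\alpha$, and also for some quadratic irrationals. For almost every $\alpha$, the number of gaps is in fact unbounded as $\lambda \to 0$. We give the couplings explicitly, and we determine the labels of these gaps in the Schwartzman group $\bbZ\alpha+\bbZ$. The proof identifies a scaling limit of the integrated density of states near the energies $\pm 2$, which is governed by the operators $-d^2/dt^2+g\cos(t^2+y)$.
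\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence of gaps in the spectrum of the Schr\"odinger operator generated by the skew shift. Gap labelling theory confines the values of the integrated density of states (IDS) on gaps to a countable group that depends only on the base dynamics. Damanik, Fillman, and Zhang \cite{DFZ} extended Johnson's approach \cite{Johnson} to all Jacobi matrices defined by continuous sampling, and they applied it to torus translations, the skew shift, and the cat map. For the cat map the group is $\bbZ$, so the spectrum is connected. For the circle rotation and the skew shift with frequency $\alpha$, the group is $\bbZ\alpha+\bbZ$, and gap labelling does not decide whether any gaps are present.

These last two systems have been expected to behave in opposite ways when the sampling function is a cosine. The rotation gives the almost Mathieu operator, which has Cantor spectrum. The skew-shift potential is believed to imitate a random one. At every nonzero coupling, it is conjectured to produce a positive Lyapunov exponent, Anderson localization, and a spectrum \emph{without gaps}. These conjectures are usually traced to Bourgain \cite[Chapter~15]{Bourgain}; see also \cite{BGS} and \cite[Section~9]{Damanik}. Statements of the no-gaps conjecture can be found in \cite{BC, HLS, KL}.

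There is considerable evidence for it. Kr\"uger showed that the spectrum contains long intervals at large coupling \cite{K2}. He also showed that there are no gaps for a CMV analogue \cite{K3}, or when the quadratic phase is replaced by a non-integer power \cite{K1}. Bourgain-Chang \cite{BC} obtained a small numerical upper bound for the length of any gap in the golden mean case. In the other direction, Avila, Bochi, and Damanik \cite{ABD1, ABD2} proved that all gaps are open for a generic continuous sampling function on $\bbT^2$. Their method relies on $C^0$ perturbations and gives no information about a fixed function such as the cosine.

We show that the no-gaps conjecture is false for almost every frequency. Before stating the result in Theorem~\ref{t.main}, we fix the setting.

Let $\alpha$ be irrational, let $\bbT=\bbR/\bbZ$, and let $T(\omega_1,\omega_2)=(\omega_1+\alpha,\omega_1+\omega_2)$ be the skew shift on $\bbT^2$. For $\lambda>0$ and $\omega\in\bbT^2$, we consider the operator in $\ell^2(\bbZ)$ given by
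\begin{equation}\label{e.operator}
\begin{split}
[H_\omega\psi](n)&=\psi(n-1)+V_\omega(n)\psi(n)+\psi(n+1),\\
V_\omega(n)&=2\lambda\cos\big(2\pi (T^n\omega)_2\big)
=2\lambda\cos\Big(2\pi\big(\omega_2+n\omega_1+\tfrac{n(n-1)}{2}\alpha\big)\Big).
\end{split}
\end{equation}
The choice $\omega=(\alpha/2,0)$ gives the potential $2\lambda\cos(\pi\alpha n^2)$. If $H_{\omega,N}$ denotes the restriction of $H_\omega$ to $\{1,\ldots,N\}$, then the IDS is
\begin{equation}\label{e.ids}
k(E)=\lim_{N\to\infty}\frac1N\int_{\bbT^2}\#\big[\sigma(H_{\omega,N})\cap(-\infty,E)\big]\,d\omega .
\end{equation}
We use the following standard facts; see \cite{DF} for the first two.
\begin{enumerate}
\item Since $T$ is minimal, $\Sigma=\Sigma_{\alpha,\lambda}=\sigma(H_\omega)$ does not depend on $\omega$.
\item The function $k$ is continuous, and $\Sigma=\supp dk$.
\item One has $k(-E)=1-k(E)$, because conjugation by $(-1)^n$ turns $H_\omega$ into $-H_{\omega+(0,1/2)}$.
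\end{enumerate}
A \emph{gap} is a bounded component of $\bbR\setminus\Sigma$, and its \emph{label} is the value of $k$ on it.

\begin{theorem}[Open Gaps for the Skew Shift]\label{t.main}
For every $M\in\bbN$ there is $\varepsilon_M\in(0,\frac1{4M})$ with the following property. Let $\alpha$ be irrational, let $p\in\bbZ$ and $q\in\bbN$ be coprime, and put $\delta=|q\alpha-p|$. If
\begin{equation}\label{e.hyp}
q\delta<\varepsilon_M \qquad\text{and}\qquad 2.24\,\frac{\delta}{\sqrt q}\le\lambda\le 2.26\,\frac{\delta}{\sqrt q},
\end{equation}
then $\Sigma_{\alpha,\lambda}$ has at least $2M$ gaps. More precisely, for each $1\le j\le M$ it has a gap with label $2j\delta$ and a gap with label $1-2j\delta$.
\end{theorem}

\begin{remark}
The number $\varepsilon_M$ does not depend on $q$. Thus the theorem is not restricted to Liouville frequencies, and a single large partial quotient is enough. Indeed, if $\alpha=[a_0;a_1,a_2,\ldots]$ has convergents $p_n/q_n$ and $\delta_n=|q_n\alpha-p_n|$, then
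\begin{equation}\label{e.cf}
q_n\delta_n<\frac1{a_{n+1}},\qquad \frac{1}{2q_{n+1}}<\delta_n<\frac{\delta_{n-1}}{a_{n+1}}.
\end{equation}
\end{remark}

The following corollaries show that the conjecture fails whether one fixes the frequency or the coupling.

\begin{coro}[Gaps at a Fixed Frequency]\label{c.frequency}
Let $\alpha$ be irrational.
\begin{enumerate}
\item[(a)] If some partial quotient $a_n$, $n\ge1$, exceeds $1/\varepsilon_1$, then $\Sigma_{\alpha,\lambda}$ is disconnected for an interval of couplings. This applies to the quadratic irrationals $[0;a,a,\ldots]$ with $a$ large.
\item[(b)] If the partial quotients are unbounded, then the number of gaps of $\Sigma_{\alpha,\lambda}$ is unbounded as $\lambda\to0$.
\item[(c)] For almost every $\alpha$ and every $M$, the set $\Lambda_M$ of couplings for which there are at least $2M$ gaps satisfies
\[
\liminf_{x\downarrow0}\frac1{\log(1/x)}\int_{\Lambda_M\cap[x,1]}\frac{d\lambda}{\lambda}>0 .
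\]
\item[(d)] For almost every $\alpha$, the labels of the gaps of the sets $\Sigma_{\alpha,\lambda}$, $\lambda>0$, generate a subgroup of index at most four in $\bbZ\alpha+\bbZ$.
\end{enumerate}
\end{coro}

\begin{proof}
Put $W_n=\delta_nq_n^{-1/2}[2.24,2.26]$. By Theorem~\ref{t.main} and \eqref{e.cf}, we have $W_n\subseteq\Lambda_M$ whenever $a_{n+1}>1/\varepsilon_M$. This gives (a) and (b). These intervals $W_n$ all have the same logarithmic length, and they are disjoint by \eqref{e.cf}. For almost every $\alpha$, the indices $n$ in question have positive density by ergodicity of the Gauss map, and $\log q_n=O(n)$ by L\'evy's theorem. This gives (c). Finally, for almost every $\alpha$ there is an $n$ with $a_{n+1},a_{n+2}>1/\varepsilon_1$. Then $2\delta_n$ and $2\delta_{n+1}$ are labels, and they generate $2(\bbZ\alpha+\bbZ)$. All labels lie in $\bbZ\alpha+\bbZ$ by \cite{DFZ}, so (d) follows.
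\end{proof}

\begin{coro}[Gaps at a Fixed Small Coupling]
For every $M$ there is $c_M>0$ such that, for all sufficiently small $\lambda>0$, the set of irrational $\alpha\in(0,1)$ for which $\Sigma_{\alpha,\lambda}$ has at least $2M$ gaps has measure at least $c_M$.
\end{coro}

\begin{proof}
Let $X=(\varepsilon_M/\lambda)^{2/3}$. For each reduced fraction $p/q\in(0,1)$ with $X/2<q\le X$, condition \eqref{e.hyp} holds for all $\alpha$ in the interval
\[
\frac pq+\frac{\lambda}{\sqrt q}\Big[\frac1{2.26},\frac1{2.24}\Big]\subseteq\Big(\frac pq,\frac pq+\frac1{X^2}\Big).
\]
These intervals are disjoint. For large $X$ there are at least $cX^2$ of them, and each has length at least $c\,\varepsilon_MX^{-2}$, where $c>0$ is an absolute constant.
\end{proof}

If we allow a higher harmonic of bounded order, no frequency is exceptional.

\begin{coro}[Gaps at Every Irrational Frequency]\label{c.every}
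For every $M$ and every irrational $\alpha$, there are an integer $1\le m\le\lceil 1/\varepsilon_M\rceil$ and a coupling $\lambda\in(0,1)$ such that the skew-shift operator with sampling function $2\lambda\cos(2\pi m\omega_2)$ has at least $2M$ spectral gaps.
\end{coro}

\begin{proof}
The spectrum in question is $\Sigma_{m\alpha,\lambda}$. By Dirichlet's theorem we can choose $m$ in the stated range and $p\in\bbZ$ with $|m\alpha-p|<\varepsilon_M$. Now apply Theorem~\ref{t.main} to the frequency $m\alpha$ with $q=1$.
\end{proof}

The gaps in Theorem~\ref{t.main} lie just outside $[-2,2]$, and we find them by computing a scaling limit there. For $g>0$ and $y\in\bbR$, consider the \emph{chirp operator}
\[
L_{g,y}=-\frac{d^2}{dt^2}+g\cos(t^2+y)\quad\text{in } L^2(\bbR).
\]
Let $\sfn_{g,y}(z)$ be the dimension of its spectral subspace for $(-\infty,z)$, and put
\[
\calN_g(z)=\frac1{2\pi}\int_0^{2\pi}\sfn_{g,y}(z)\,dy .
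\]

\begin{theorem}[Scaling Limit of the IDS]\label{t.scaling}
Let $G\subseteq(0,\infty)$ and $K\subseteq(-\infty,0)$ be compact, and let $\eta>0$. There is $\varepsilon>0$ with the following property. Let $\alpha$ be irrational, let $p\in\bbZ$ and $q\in\bbN$ be coprime, and put $\delta=|q\alpha-p|$. If $q\delta<\varepsilon$ and $g=2\lambda\sqrt q/(\pi\delta)$ belongs to $G$, then
\begin{equation}\label{e.scaling}
\calN_g(z-\eta)\le\frac1\delta\,k\Big(-2+\frac{\pi\delta}{q}z\Big)\le\calN_g(z+\eta)\quad\text{for all } z\in K.
\end{equation}
\end{theorem}

\begin{remark}
(a) The mechanism behind the gaps is the following. After rescaling, the potential is exactly a sum of chirps $g\cos((t-t_m)^2+y_m)$ with widely spaced centers $t_m$. Far from its center, a chirp acts like the attractive potential $-g^2/(8t^2)$. For $g>\sqrt2$ this exceeds the Hardy threshold, so the negative eigenvalues of $L_{g,y}$ accumulate geometrically at zero. The phase $y$ moves these eigenvalues. We prove that for $g$ slightly above $\sqrt2$ it does not move them far enough to fill the spaces between them. The gaps are therefore present however random the sequence $y_m$ may look.

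(b) Several ingredients are classical. The decomposition into chirps is a form of the theta transformation used for Weyl sums in \cite{HL,FJK}. Related asymptotics were applied to the skew-shift operator in \cite{HLS}. The passage from the lattice to point interactions is used in \cite{BFLT}. Effective inverse-square potentials and critical couplings for oscillating potentials go back to Willett \cite{Willett} and Wong \cite{Wong}; see also \cite{DHS,Read}, and see \cite{KS} for the eigenvalue asymptotics of inverse-square potentials. The new points here are the scaling limit, which is uniform in $q$, and the existence of gaps common to all phases $y$ (Proposition~\ref{p.chirpgaps}).
\end{remark}

\section{Preliminaries}

\subsection{Oscillation Theory for Chirp Operators}\label{ss.osc}

If a real function $u\in H^1(\bbR)$ is supported in $\{|t|\ge R\}$ with $R\ge1$, then integration by parts gives
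\[
\Big|\int\cos(t^2+y)\,u(t)^2\,dt\Big|\le \frac CR\,\|u\|_{H^1}^2 .
\]
By Persson's formula for the bottom of the essential spectrum \cite[Chapter~3]{CFKS}, the essential spectrum of $L_{g,y}$ lies in $[0,\infty)$. Hence $\sfn_{g,y}(z)$ is finite for $z<0$. Since
\begin{equation}\label{e.normcont}
\|L_{g,y}-L_{g',y'}\|\le|g-g'|+g|y-y'|,
\end{equation}
it is also bounded as a function of $y$.

The potential is even, so $L_{g,y}$ is unitarily equivalent to the direct sum of the Neumann and Dirichlet operators on $(0,\infty)$. For $r>0$, let $u_{\rm e}$ and $u_{\rm o}$ be nonzero real even and odd solutions of
\begin{equation}\label{e.ode}
u_{tt}=\big(g\cos(t^2+y)+r^2\big)u ,
\end{equation}
and let $Z_{\rm e}$ and $Z_{\rm o}$ be their numbers of zeros in $(0,\infty)$. The Sturm oscillation theorem \cite[Section~14]{Weidmann} says that $Z_{\rm e}$ and $Z_{\rm o}$ are the numbers of Neumann and Dirichlet eigenvalues below $-r^2$. Moreover, the zeros of the two solutions interlace and $u_{\rm o}(0)=0$. Therefore
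\begin{equation}\label{e.sturm}
\sfn_{g,y}(-r^2)=Z_{\rm e}+Z_{\rm o},\qquad Z_{\rm o}\le Z_{\rm e}.
\end{equation}

\subsection{The Potential as a Sum of Chirps}

Let $p$ and $q$ be coprime and $\delta=|q\alpha-p|$. We set
\begin{equation}\label{e.params}
h=\sqrt{\frac{\pi\delta}{q}},\qquad D=\frac{h}{\delta}=\frac{\pi}{qh}=\sqrt{\frac{\pi}{q\delta}},\qquad g=\frac{2\lambda}{\sqrt q\,h^2}=\frac{2\lambda\sqrt q}{\pi\delta}.
\end{equation}
Thus $q\delta$ is small precisely when $D$ is large, and $h\le\pi/D$. We regard $\omega_1$ as a number in $[0,1)$.

\begin{prop}\label{p.poisson}
There are real numbers $t_m=t_0+mD$ and $y_m^0$, $m\in\bbZ$, which do not depend on $\omega_2$, such that the following holds with $\varsigma=\sgn(q\alpha-p)$ and $y_m=y_m^0+2\pi\varsigma\omega_2$. For every real, compactly supported $f\in H^1(\bbR)$,
\begin{equation}\label{e.poisson}
\frac1h\sum_{n\in\bbZ}V_\omega(n)f(nh)=g\sum_{m\in\bbZ}\int_\bbR\cos\big((t-t_m)^2+y_m\big)f(t)\,dt ,
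\end{equation}
and the series on the right converges absolutely.
\end{prop}

\begin{proof}
Write $\bfe(x)=e^{2\pi ix}$ and $\widetilde\omega=\omega_1+(p-\alpha)/2$. Then
\[
\omega_2+n\omega_1+\frac{n(n-1)}2\alpha=\frac{pn(n-q)}{2q}+\omega_2+n\widetilde\omega+\frac{\varsigma\delta n^2}{2q}.
\]
The sequence $b_n=\bfe(pn(n-q)/(2q))$ has period $q$. Hence $b_n=\sum_{m=0}^{q-1}\gamma_m\bfe(mn/q)$, where we extend $\gamma_m$ periodically to $\bbZ$. Since $p$ and $q$ are coprime,
\[
\sum_{n=0}^{q-1}b_{n+l}\overline{b_n}=b_l\sum_{n=0}^{q-1}\bfe(pnl/q)=0\quad\text{unless } q\mid l.
\]
It follows that $|\gamma_m|=q^{-1/2}$ for all $m$.

If $F\in H^1(\bbR)$ has compact support, then its periodization lies in $H^1(\bbT)$ and has an absolutely convergent Fourier series. Applying Poisson summation to $F(x)\bfe(mx/q)$ for $0\le m<q$ therefore gives
\[
\sum_{n\in\bbZ}b_nF(n)=\sum_{m\in\bbZ}\gamma_m\int_\bbR F(x)\,\bfe(mx/q)\,dx .
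\]
Take $F(x)=f(hx)\,\bfe(\omega_2+x\widetilde\omega+\varsigma\delta x^2/(2q))$ and substitute $t=hx$. With $t_m=-\varsigma\pi(\widetilde\omega+m/q)/h$, the $m$th term on the right becomes
\[
\frac{\gamma_m}{h}\int_\bbR f(t)\exp\Big(i\varsigma\big[(t-t_m)^2-t_m^2\big]+2\pi i\omega_2\Big)\,dt .
\]
Multiplying by $2\lambda/h$ and taking real parts yields \eqref{e.poisson} with $y_m^0=\varsigma\arg\gamma_m-t_m^2$. Finally, $t_{m+1}-t_m=-\varsigma D$, and we reverse the index if necessary.
\end{proof}

The chirps in \eqref{e.poisson} do not decay. Nevertheless, near the center of one of them, the sum of all the others is small as a quadratic form.

\begin{prop}\label{p.far}
There is an absolute constant $C$ such that, for all $D\ge2$ and all $f\in H^1(\bbR)$ supported in $[-\frac34D,\frac34D]$,
\[
\sum_{m\ne0}\Big|\int_\bbR e^{i(t-mD)^2}f(t)\,dt\Big|\le CD^{-1/2}\|f\|_{H^1}.
\]
\end{prop}

\begin{proof}
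Call the $m$th integral $I_m$. Integration by parts gives
\[
I_m=\frac i2\int e^{i(t-mD)^2}\Big(\frac{f'(t)}{t-mD}-\frac{f(t)}{(t-mD)^2}\Big)dt .
\]
On the support of $f$ we have $|t-mD|\ge|m|D/4$, and so $\big|\frac1{t-mD}+\frac1{mD}\big|\le\frac3{m^2D}$. Consequently,
\[
|I_m|\le\frac{|J_m|}{2|m|D}+\frac{C}{m^2D}\big(\|f\|_1+\|f'\|_1\big),\qquad J_m=\int e^{it^2}f'(t)\,e^{-2imDt}\,dt .
\]
The second term is acceptable because $\|f\|_1+\|f'\|_1\le CD^{1/2}\|f\|_{H^1}$. For the first, cover the support by at most $D^2$ disjoint intervals of length $\pi/D$. The functions $e^{-2imDt}$ are orthogonal on each of these. The inequalities of Cauchy--Schwarz and Bessel give
\[
\sum_m|J_m|^2\le D^2\cdot\frac\pi D\,\|f'\|_2^2 .
\]
Hence $\sum_{m\neq0}|J_m|/(|m|D)\le CD^{-1/2}\|f'\|_2$.
\end{proof}

\section{Proof of Main Theorem}

In this section we show that the operators $L_{g,y}$, $y\in\bbR$, have infinitely many gaps in common. We then deduce Theorem~\ref{t.main} with the help of Theorem~\ref{t.scaling}, whose proof is independent of this section and is given in Section~\ref{s.scaling}.

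\begin{prop}\label{p.chirpgaps}
Let $1.42\le g\le1.44$ and $\nu=(g^2/8-1/4)^{1/2}$. There is $r_0=r_0(g)$, bounded above and below by positive absolute constants, such that the numbers $r_j=r_0e^{-\pi j/\nu}$ have the following property. If $j\ge1$ and $|\log(r/r_j)|\le0.01$, then
\[
\sfn_{g,y}(-r^2)=2j\quad\text{for every } y\in\bbR .
\]
\end{prop}

\begin{proof}
Put $\kappa=g/2$, $s_1=1.7$, and $s_2=10^5$. Then
\[
\kappa\le0.72,\qquad \nu^2=\frac{\kappa^2}2-\frac14,\qquad 0.04\le\nu\le0.1 .
\]
In view of \eqref{e.sturm}, it suffices to prove that
\begin{equation}\label{e.goal}
Z_{\rm e}\le j\le Z_{\rm o}.
\end{equation}
We follow the solutions of \eqref{e.ode} through three ranges of $s=t^2$, separated by $s_1$ and $s_2$. In the last range we compare them with a reference equation that does not involve $y$.
\medskip

\textbf{Step 1: The reference equation.} Consider
\begin{equation}\label{e.ref}
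\frac{d\psi}{d\tau}=\nu\big(1-e^{2\tau}\sin^2\psi\big).
\end{equation}
For $\beta\in\bbR$, let $\psi_\beta$ be the solution determined by
\[
\psi_\beta(\tau)=\nu(\tau+\beta)-\nu\int_{-\infty}^\tau e^{2x}\sin^2\psi_\beta(x)\,dx .
\]
It exists and is unique on $(-\infty,0]$ by the contraction principle, and it extends to $\bbR$. We have
\begin{equation}\label{e.refbounds}
\tau+\beta-\tfrac12e^{2\tau}\le\nu^{-1}\psi_\beta(\tau)\le\tau+\beta .
\end{equation}
Solutions do not cross, so $\psi_\beta$ increases with $\beta$. Also $\psi_{\beta+\pi/\nu}=\psi_\beta+\pi$, and multiples of $\pi$ can only be crossed upwards.

Let $\beta_*$ be the infimum of those $\beta$ for which $\psi_\beta$ is eventually nonnegative. Taking $\tau=0$ in \eqref{e.refbounds} shows that $\beta_*\le1/2$. If $\beta<-\pi/(2\nu)$, then $\psi_\beta<-\pi/2$ for $\tau\le0$. This persists for $\tau>0$, where the right side of \eqref{e.ref} is negative at $\psi=-\pi/2$. Thus $-\pi/(2\nu)\le\beta_*\le1/2$, and
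\begin{equation}\label{e.threshold}
\begin{aligned}
\beta<\beta_*+j\pi/\nu&\implies\psi_\beta(\tau)<j\pi\ \text{ for all }\tau,\\
\beta>\beta_*+j\pi/\nu&\implies\psi_\beta(\tau)\ge j\pi\ \text{ for all large }\tau .
\end{aligned}
\end{equation}
Define $r_0=\nu s_1^{-1/2}e^{0.26-\beta_*}$, which is bounded as claimed. From now on, fix $y\in\bbR$, $j\ge1$, and $r$ with $|\log(r/r_j)|\le0.01$. With $\rho=\log\big(\nu/(r\sqrt{s_1})\big)$, the last condition reads
\begin{equation}\label{e.window}
\rho+0.25\le\beta_*+j\pi/\nu\le\rho+0.27 .
\end{equation}
In particular $\rho\ge\pi/(2\nu)-0.27>15$, so that
\begin{equation}\label{e.rsmall}
r\le10^{-4}\nu .
\end{equation}
\smallskip

\textbf{Step 2: A Pr\"ufer angle.} For $t>0$ put $s=t^2$ and $\theta=s+y$. In the rest of this proof, primes denote derivatives in $s$. Given a nonzero real solution $u$ of \eqref{e.ode}, let
\[
a=t^{-1/2}u,\qquad c=t^{1/2}u_t-\big(\tfrac12+\kappa\sin\theta\big)a .
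\]
Using $2s\,\frac{d}{ds}=t\,\frac{d}{dt}$, we find
\begin{equation}\label{e.ac}
2sa'=c+\kappa a\sin\theta,\qquad 2sc'=\big(\tfrac14-\kappa^2\sin^2\theta+r^2s\big)a-\kappa c\sin\theta .
\end{equation}
Note that $\frac14-\kappa^2\sin^2\theta=-\nu^2+\frac{\kappa^2}2\cos2\theta$. To remove the oscillating terms, define
\begin{align*}
\Phi(s)&=\kappa\int_s^\infty\frac{\sin(x+y)}{x}\,dx,\\
P(s)&=\int_s^\infty\frac{\Phi(x)}{2x}\,dx=\frac\kappa2\int_s^\infty\frac{\log(x/s)}{x}\sin(x+y)\,dx,\\
\Psi(s)&=-\frac{\kappa^2}4\int_s^\infty\frac{e^{-\Phi(x)}}{x}\cos(2x+2y)\,dx .
\end{align*}
These functions satisfy
\begin{equation}\label{e.bounds}
|\Phi(s)|\le\frac\kappa s,\qquad |P(s)|\le\frac{\kappa}{2s^2},\qquad|\Psi(s)|\le\frac{\kappa^2e^{-\Phi(s)}}{4s}\le\frac{0.13\,e^{-\Phi(s)}}{s}.
\end{equation}
For the first two bounds, write the sine as the imaginary part of $e^{i(x+y)}$ and rotate the contour to $x=s+iv$, $v\ge0$. Then use $|s+iv|\ge s$ and $|\log(1+iv/s)|\le v/s$. The third bound follows from the second mean value theorem, since $e^{-\Phi(s)}/s$ has derivative $e^{-\Phi}(\kappa\sin\theta-1)/s^2<0$. In particular,
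\begin{equation}\label{e.bounds1}
|\Phi|\le0.424,\qquad e^{|\Phi|}\le1.53,\qquad|P|\le\tfrac18\qquad\text{for } s\ge s_1 .
\end{equation}

Set $A=e^{\Phi/2}a$ and $B=e^{-\Phi/2}c-\Psi A$. Then \eqref{e.ac} becomes
\[
2sA'=e^\Phi(B+\Psi A),\qquad 2sB'=e^{-\Phi}(r^2s-\nu^2)A-\Psi e^\Phi(B+\Psi A).
\]
Let $\varphi$ be a continuous function such that $(\nu A,B)$ is a real multiple of $(\sin\varphi,\cos\varphi)$. It is determined up to a multiple of $\pi$, and it obeys
\begin{equation}\label{e.prufer}
2s\varphi'=\nu e^\Phi\Big(\cos\varphi+\frac\Psi\nu\sin\varphi\Big)^2+\nu e^{-\Phi}\Big(1-\frac{r^2s}{\nu^2}\Big)\sin^2\varphi .
\end{equation}
The zeros of $u$ are the points where $\varphi\in\pi\bbZ$, and $\varphi'>0$ at each of them.

Let $\varphi_0$ and $\varphi_1$ be the solutions of \eqref{e.prufer} on $[s_1,\infty)$ with
\[
\varphi_0(s_1)=0,\qquad\varphi_1(s_1)=\nu/2 .
\]
Both are nonnegative.
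\medskip

\textbf{\boldmath Step 3: The range $0<s\le s_1$.} The coefficient in \eqref{e.ode} is at least $-(1.2)^2$, and $(\pi/2.4)^2>s_1$. By Sturm comparison, neither $u_{\rm e}$ nor $u_{\rm o}$ vanishes for $0<s\le s_1$. We may therefore normalize their angles by $\varphi_{\rm e}(s_1)\in(-\pi,0)$ and $\varphi_{\rm o}(s_1)\in(0,\pi)$.

For the odd solution, the ratio $\zeta=c/a$ satisfies
\[
2s\zeta'=\tfrac14+r^2s-(\zeta+\kappa\sin\theta)^2,\qquad\zeta(0+)=\tfrac12-\kappa\sin y .
\]
By \eqref{e.rsmall}, the right side of this equation is negative when $\zeta=\kappa+0.501$ and $s\le s_1$. Hence $\zeta(s_1)\le\kappa+0.501\le1.221$. At $s=s_1$, the bounds \eqref{e.bounds} and \eqref{e.bounds1} now give
\[
\nu\cot\varphi_{\rm o}=\frac BA=e^{-\Phi}\zeta-\Psi\le1.53\Big(1.221+\frac{0.13}{1.7}\Big)<1.99<2\cos\frac\nu2\le\nu\cot\frac\nu2 .
\]
Thus $\varphi_{\rm o}(s_1)>\nu/2$. Since solutions of \eqref{e.prufer} do not cross,
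\begin{equation}\label{e.order}
\varphi_{\rm e}<\varphi_0\quad\text{and}\quad\varphi_{\rm o}>\varphi_1\quad\text{on }[s_1,\infty).
\end{equation}
\smallskip

\textbf{\boldmath Step 4: The range $s_1\le s\le s_2$.} Put $\ell(s)=\frac12\log(s/s_1)$. We claim that
\begin{equation}\label{e.separation}
\nu^{-1}\varphi_0(s_2)\le\ell(s_2)+0.242,\qquad\nu^{-1}\varphi_1(s_2)\ge\ell(s_2)+0.284 .
\end{equation}
Neither bound depends on $y$, and the room between them is what produces the gaps.

Let $\varphi$ be $\varphi_0$ or $\varphi_1$, and write $\xi=\varphi/\nu$ and $S=\nu^{-1}\sin\varphi$. Then $|S|\le\min\{\xi,\nu^{-1}\}$. Equation \eqref{e.prufer} reads
\[
2s\xi'=e^\Phi+2e^\Phi\Psi S\cos\varphi+\big(e^\Phi\Psi^2-2\nu^2\sinh\Phi\big)S^2-e^{-\Phi}r^2sS^2 .
\]
For $|x|\le0.424$ one has $0\le e^x-1-x\le0.59x^2$ and $|\sinh x|\le1.04|x|$. Together with \eqref{e.rsmall}, \eqref{e.bounds}, and \eqref{e.bounds1}, this yields
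\begin{gather*}
0\le e^\Phi-1-\Phi\le\frac{0.31}{s^2},\qquad|2e^\Phi\Psi|\le\frac{0.26}{s},\qquad 0\le e^{-\Phi}r^2S^2\le2\cdot10^{-8},\\
e^\Phi\Psi^2\le\frac{0.016}{s},\qquad2\nu^2|\sinh\Phi|\le\frac{0.016}{s}.
\end{gather*}
Consider $w=\xi-\ell+P$, for which $2sw'=2s\xi'-1-\Phi$. At every point where $w\le3/8$, we have $\xi\le\ell+\frac12$, and hence
\begin{equation}\label{e.w}
-F-10^{-8}\le w'\le F+\frac{0.155}{s^3},\qquad F=\frac{0.13(\ell+\frac12)+0.016(\ell+\frac12)^2}{s^2}.
\end{equation}
The integrals of $(\ell+\frac12)s^{-2}$ and $(\ell+\frac12)^2s^{-2}$ over $[s_1,\infty)$ are $1/s_1$ and $5/(4s_1)$. Therefore
\[
\int_{s_1}^\infty F\,ds=\frac{0.15}{1.7}<0.089,\qquad\int_{s_1}^\infty\frac{0.155}{s^3}\,ds<0.027,\qquad\int_{s_1}^{s_2}10^{-8}\,ds<0.001 .
\]

For $\varphi=\varphi_0$ we have $w(s_1)\le1/8$. As long as $w\le3/8$, integrating \eqref{e.w} gives
\[
w\le0.125+0.089+0.027=0.241.
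\]
So $w$ never reaches $3/8$, and this bound holds at $s_2$.

For $\varphi=\varphi_1$ we have $w(s_1)\ge3/8$. If $w(s_2)<3/8$, we integrate \eqref{e.w} from the last point at which $w=3/8$. In either case,
\[
w(s_2)\ge0.375-0.089-0.001=0.285 .
\]
Since $|P(s_2)|<0.001$, the claim \eqref{e.separation} follows.
\medskip

\textbf{\boldmath Step 5: The range $s\ge s_2$.} Here $|\Phi|\le0.72/s$ and $|\Psi|/\nu\le3.3/s$. It follows that both $e^{-\Phi}$ and
\[
e^\Phi\Big(\cos\varphi+\frac\Psi\nu\sin\varphi\Big)^2+e^{-\Phi}\sin^2\varphi
\]
lie between $1-5/s$ and $1+5/s$. Introduce the two variables
\[
\tau_\pm(s)=\log\frac{r\sqrt s}{\nu}\mp\frac5{2s}\mp0.001=\ell(s)-\rho\mp\frac5{2s}\mp0.001 .
\]
They increase to infinity, and they satisfy
\[
2s\tau_\pm'=1\pm\frac5s,\qquad e^{2\tau_+}\le\frac{1-5/s}{1+5/s}\cdot\frac{r^2s}{\nu^2},\qquad e^{2\tau_-}\ge\frac{1+5/s}{1-5/s}\cdot\frac{r^2s}{\nu^2}.
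\]
Hence every solution of \eqref{e.prufer} obeys
\begin{equation}\label{e.subsuper}
\frac{d\varphi}{d\tau_+}\le\nu\big(1-e^{2\tau_+}\sin^2\varphi\big),\qquad\frac{d\varphi}{d\tau_-}\ge\nu\big(1-e^{2\tau_-}\sin^2\varphi\big).
\end{equation}
At $s=s_2$ we have $|\tau_\pm-(\ell-\rho)|\le0.002$, and $e^{2\tau_+}\le0.001$ by \eqref{e.rsmall}. Thus \eqref{e.refbounds} and \eqref{e.separation} show that
\[
\varphi_0(s)\le\psi_{\rho+0.245}\big(\tau_+(s)\big),\qquad\varphi_1(s)\ge\psi_{\rho+0.28}\big(\tau_-(s)\big)
\]
at $s=s_2$. By \eqref{e.subsuper} and the comparison principle for \eqref{e.ref}, both inequalities hold for all $s\ge s_2$.

Now \eqref{e.threshold}, \eqref{e.window}, and \eqref{e.order} imply that $\varphi_{\rm e}<j\pi<\varphi_{\rm o}$ for all large $s$. Recall that each multiple of $\pi$ is crossed at most once, and only upwards. Since $\varphi_{\rm e}(s_1)\in(-\pi,0)$, the only multiples of $\pi$ that $\varphi_{\rm e}$ can meet are $0,\pi,\ldots,(j-1)\pi$. Since $\varphi_{\rm o}(s_1)\in(0,\pi)$, the angle $\varphi_{\rm o}$ meets each of $\pi,\ldots,j\pi$. This proves \eqref{e.goal}.
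\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $G=[1.42,1.44]$. The numbers $r_j(g)$ with $g\in G$ and $1\le j\le M$ lie in a compact subset of $(0,\infty)$. Hence the intervals
\[
I_j(g)=\{-r^2:|\log(r/r_j(g))|<0.005\}
\]
are contained in a single compact set $K\subseteq(-\infty,0)$. By Proposition~\ref{p.chirpgaps}, there is $\eta>0$, depending only on $M$, such that
\[
\calN_g(z-\eta)=\calN_g(z+\eta)=2j\quad\text{for } g\in G,\ 1\le j\le M,\ z\in I_j(g).
\]
Choose a positive $\varepsilon_M<1/(4M)$ smaller than the $\varepsilon$ that Theorem~\ref{t.scaling} provides for $G$, $K$, and $\eta$.

Assume \eqref{e.hyp}. Then $g=2\lambda\sqrt q/(\pi\delta)$ lies in $[4.48/\pi,4.52/\pi]\subseteq G$. By \eqref{e.scaling},
\[
k(E)=2j\delta\quad\text{for all } E\in-2+\frac{\pi\delta}{q}I_j(g).
\]
This open interval is disjoint from $\Sigma=\supp dk$. Since $0<2j\delta<1/2$, there is spectrum on both sides of it, so it lies in a gap with label $2j\delta$. Its reflection in the origin lies in a gap with label $1-2j\delta$. These $2M$ labels are distinct, and hence so are the gaps.
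\end{proof}

\section{The Scaling Limit of the Integrated Density of States}\label{s.scaling}

It remains to prove Theorem~\ref{t.scaling}. We first express the eigenvalue count for $H_{\omega,N}$ as the index of a quadratic form on an interval. We then localize this form near the centers $t_m$ of Proposition~\ref{p.poisson}. Functions in this section are real-valued, and primes denote derivatives in $t$. The \emph{index} of a form is the largest dimension of a subspace on which it is negative definite.

\begin{proof}[Proof of Theorem~\ref{t.scaling}]
Since $\calN_g$ is nondecreasing, we may assume $K+\eta\subseteq(-\infty,0)$. We use the notation \eqref{e.params}, so we must prove \eqref{e.scaling} for large $D$. Below, all constants and all lower bounds imposed on $D$ depend only on $G$, $K$, and $\eta$.

Fix $z\in K$, put $E=-2+h^2z$, and define $r>0$ by $E=-2\cosh(rh)$. Since $h\le\pi/D$,
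\begin{equation}\label{e.rz}
r^2=-z+O(D^{-2}),\qquad\frac{rh}{\sinh(rh)}=1+O(D^{-2}).
\end{equation}
For compactly supported $u\in H^1(\bbR)$, let
\[
Q(u)=\int\big(u'^2+r^2u^2\big)\,dt+\frac{r}{\sinh(rh)}\sum_{n\in\bbZ}V_\omega(n)u(nh)^2 .
\]
Let $\iota_N(\omega)$ be the index of $Q$ on $H_0^1(U_N)$, where $U_N=(0,(N+1)h)$.
\medskip

\textbf{Step 1: Passing to the line.} The space $H^1_0(U_N)$ is the direct sum of two subspaces. The first consists of the functions that vanish on $h\bbZ$. The second consists of those that solve $u''=r^2u$ between consecutive points of $h\bbZ$. Integration by parts shows that these subspaces are $Q$-orthogonal, and $Q$ is positive on the first. For $u$ in the second,
\[
\int_{nh}^{nh+h}\big(u'^2+r^2u^2\big)\,dt=\frac{r}{\sinh(rh)}\Big[\big(u_n^2+u_{n+1}^2\big)\cosh(rh)-2u_nu_{n+1}\Big],
\]
where $u_n=u(nh)$. With $\psi(n)=(-1)^nu_n$, it follows that
\[
Q(u)=\frac{r}{\sinh(rh)}\big\langle\psi,(H_{\omega,N}-E)\psi\big\rangle .
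\]
Consequently,
\begin{equation}\label{e.index}
\iota_N(\omega)=\#\big[\sigma(H_{\omega,N})\cap(-\infty,E)\big].
\end{equation}
\smallskip

\textbf{Step 2: Comparison with a single chirp.} With $t_m$ and $y_m$ as in Proposition~\ref{p.poisson}, let
\[
Q_m(u)=\int\Big(u'^2+\big[g\cos\big((t-t_m)^2+y_m\big)-z\big]u^2\Big)dt .
\]
This is the form of $L_{g,y_m}-z$, translated by $t_m$. Suppose that $u$ is supported within distance $\frac34D$ of $t_m$. We apply Proposition~\ref{p.poisson} to $f=u^2$ and Proposition~\ref{p.far} to its translate, noting that $\|u^2\|_{H^1}\le2\|u\|_{H^1}^2$. Together with \eqref{e.rz}, this gives
\begin{equation}\label{e.compare}
|Q(u)-Q_m(u)|\le\vartheta\|u\|_{H^1}^2\le\vartheta\big(Q_m(u)+(g+1)\|u\|_2^2\big),\qquad\vartheta=CD^{-1/2}.
\end{equation}
We take $D$ so large that $\vartheta<1/2$.
\medskip

\textbf{Step 3: The upper bound.} Fix a smooth function $\chi$, supported in $[-\frac34,\frac34]$, with $\sum_m\chi(x-m)^2=1$. Put $\chi_m(t)=\chi((t-t_m)/D)$. Expanding the derivatives gives the IMS localization formula (compare \cite[Chapter~3]{CFKS}),
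\[
Q(u)=\sum_mQ(\chi_mu)-\int\sum_m(\chi_m')^2u^2\,dt .
\]
The last integral is at most $CD^{-2}\sum_m\|\chi_mu\|_2^2$. By \eqref{e.compare}, for large $D$ we obtain
\[
Q(u)\ge(1-\vartheta)\sum_m\big(Q_m(\chi_mu)-\eta\|\chi_mu\|_2^2\big).
\]
The $m$th term is nonnegative if $\chi_mu$ is orthogonal to the translated eigenfunctions of $L_{g,y_m}$ with eigenvalues below $z+\eta$. This imposes $\sfn_{g,y_m}(z+\eta)$ linear conditions on $u$. Hence
\begin{equation}\label{e.upper}
\iota_N(\omega)\le\sum_{m:\ \operatorname{dist}(t_m,U_N)\le D}\sfn_{g,y_m}(z+\eta).
\end{equation}
\smallskip

\textbf{Step 4: The lower bound.} We claim that there is $R<\infty$ with the following property. For every $(g,y,z)\in G\times[0,2\pi]\times K$, there is a subspace of $C_c^\infty(-R,R)$ of dimension at least $\sfn_{g,y}(z-\eta)$ on which
\begin{equation}\label{e.trial}
\langle u,(L_{g,y}-z)u\rangle\le-\tfrac12\eta\|u\|_2^2 .
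\end{equation}
Indeed, by \eqref{e.normcont} and compactness, there are finitely many triples $(g_i,y^{(i)},z_i)$ such that every $L_{g,y}-z$ differs from some $L_i=L_{g_i,y^{(i)}}-z_i$ by at most $\eta/4$ in norm. This $L_i$ then has at least $\sfn_{g,y}(z-\eta)$ eigenvalues strictly below $-3\eta/4$. For each $i$, approximate the finitely many eigenfunctions of $L_i$ with such eigenvalues in $H^1$ by smooth compactly supported functions. This gives a subspace of the same dimension on which $\langle u,L_iu\rangle\le-\frac34\eta\|u\|_2^2$, and \eqref{e.trial} follows. Only finitely many subspaces are involved, so one $R$ serves for all of them.

Take $D>2R$. For each $m$, translate the subspace for $(g,y_m,z)$ by $t_m$. By \eqref{e.compare} and \eqref{e.trial}, the form $Q$ is negative definite on the translated subspace when $D$ is large. Functions belonging to different $m$ have disjoint supports. Hence
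\begin{equation}\label{e.lower}
\iota_N(\omega)\ge\sum_{m:\ [t_m-D,\,t_m+D]\subseteq U_N}\sfn_{g,y_m}(z-\eta).
\end{equation}
\smallskip

\textbf{Step 5: Averaging.} The ranges of summation in \eqref{e.upper} and \eqref{e.lower} do not depend on $\omega_2$, and each contains $Nh/D+O(1)=N\delta+O(1)$ indices. For fixed $\omega_1$ and $m$, the phase $y_m$ is uniformly distributed modulo $2\pi$ as $\omega_2$ runs over $\bbT$. Therefore
\[
\big(N\delta+O(1)\big)\calN_g(z-\eta)\le\int_{\bbT^2}\iota_N(\omega)\,d\omega\le\big(N\delta+O(1)\big)\calN_g(z+\eta).
\]
Divide by $N\delta$ and let $N\to\infty$. By \eqref{e.index} and \eqref{e.ids}, this gives \eqref{e.scaling}.
\end{proof}

\begin{remark}
We close with the limitations of the result.

(i) The window $[2.24,2.26]$ was chosen so that every estimate can be checked by hand, and we do not claim that it is maximal. By Theorem~\ref{t.scaling}, any common gap of the operators $L_{g,y}$, $y\in\bbR$, on the negative axis produces gaps for the skew shift when $q\delta$ is small, whatever the value of $g$.

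(ii) In our window the numbers $r_j$ are very small, and so is the resulting $\varepsilon_M$. Theorem~\ref{t.main} therefore does not conflict with the numerical results of \cite{BC,KL}. It does not decide whether the spectrum of \eqref{e.operator} is connected when all partial quotients of $\alpha$ are at most $1/\varepsilon_1$. This null set of frequencies includes the golden mean, for which we obtain gaps only with a higher harmonic (Corollary~\ref{c.every}).

(iii) The gaps found here occur at small coupling and near the energies $\pm2$. The argument says nothing about gaps in the bulk of the spectrum, and it does not affect the conjectures on the Lyapunov exponent and localization.
\end{remark}

\end{document}
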